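\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cor}{cor}

\title{Rationality Problems for Relation Modules of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R^{ab}$ be a relation module of a finite group $G$, so that $\C(R^{ab})^G$ is the center of a generic $G$-crossed product. We prove that if this field is retract rational, then every non-cyclic Sylow $p$-subgroup $P$ of $G$ is isomorphic to $C_{p^a}\times C_p$, and $N_G(P)$ acts on $P/P^p$ with all possible determinants. For groups of odd order it follows that the field is retract rational if and only if all Sylow subgroups are cyclic. The proof rests on a theorem about arbitrary $G$-lattices $M$, which applies where the unramified Brauer group is known to vanish. For example, if $G$ is a product of two cyclic $p$-groups and $\C(M)^G$ is retract rational, then $H^1(G,[M]^{fl})$ has order at most $2$. For the Klein four group this condition is also sufficient.
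\end{abstract}

\noindent\textit{Mathematics Subject Classification.} 14E08, 14F22, 16K20, 20C10.

\noindent\textit{Keywords and phrases.} Rationality problem, relation module, generic crossed product, multiplicative invariants, strong coniveau.

\section{Introduction}

Let $G$ be a finite group and let $1\to R\to F\to G\to 1$ be a presentation, where $F$ is free of finite rank $d\ge 2$. The relation module $R^{ab}=R/[R,R]$ is a faithful $G$-lattice. Its multiplicative invariant field $\C(R^{ab})^G$ is the center of a generic $G$-crossed product \cite{Sn,Da}. Up to stable isomorphism this field depends only on $G$. Its rationality is the analogue for crossed products of the rationality problem for the center of the generic division algebra \cite[Section 5]{ABGV}.

Snider \cite{Sn} proved stable rationality for the Klein four group and for the dihedral groups of order $2n$ with $n$ odd. These results were sharpened by Hoshi, Kang and Yamasaki \cite{HKY} and extended to some further groups by David \cite{Da}. For a general group the following is known. We call a group \emph{bicyclic} if it is abelian and can be generated by two elements.

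\begin{theorem}[{Saltman, Kang, Barge \cite{Sa1,Sa2,Ka,Ba}}]\label{t:known}
Let $G$ be a finite group.
\begin{enumerate}
\item[{\rm (1)}] If all Sylow subgroups of $G$ are cyclic, then $\C(M)^G$ is retract rational for every $G$-lattice $M$.
\item[{\rm (2)}] If all Sylow subgroups of $G$ are bicyclic, then the unramified Brauer group of $\C(M)^G$ is zero for every $G$-lattice $M$.
\item[{\rm (3)}] If some Sylow subgroup is not bicyclic, then the unramified Brauer group of $\C(R^{ab})^G$ is not zero.
\end{enumerate}
\end{theorem}

This leaves the groups whose Sylow subgroups are bicyclic and not all cyclic. David \cite{Da} records that stable rationality is unknown already for $C_p\times C_p$ with $p$ odd. In \cite{HKY} the problem is raised for an arbitrary group, and also for the lattices of rank at least $6$ over the Klein four group.

Our results are stated in terms of the decomposition of the diagonal (Definition \ref{d:diag}), which is a consequence of retract rationality.

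\begin{theorem}\label{t:rel}
Let $G$ be a finite group. If $\C(R^{ab})^G$ has a decomposition of the diagonal, then for every prime $p$ a Sylow $p$-subgroup $P$ of $G$ satisfies one of the following conditions.
\begin{enumerate}
\item[{\rm (i)}] $P$ is cyclic.
\item[{\rm (ii)}] $P\simeq C_{p^a}\times C_p$ with $a\ge 1$, and the determinant of the action on $P/P^p$ maps $N_G(P)$ onto $\F_p^\times$.
\end{enumerate}
The converse holds if {\rm (ii)} occurs for no odd prime.
\end{theorem}

\begin{theorem}\label{t:classes}
Let $G$ be a finite group.
\begin{enumerate}
\item[{\rm (1)}] If $|G|$ is odd, then $\C(R^{ab})^G$ is retract rational if and only if all Sylow subgroups of $G$ are cyclic.
\item[{\rm (2)}] If $G$ is nilpotent, then $\C(R^{ab})^G$ is retract rational if and only if $G\simeq C_n$ or $C_n\times C_2$ for some $n$. It is then stably rational.
\item[{\rm (3)}] If $G$ is non-abelian and simple, then $\C(R^{ab})^G$ has a decomposition of the diagonal if and only if $G\simeq PSL_2(\F_\ell)$ for a prime $\ell\ge5$ with $\ell\equiv\pm3\pmod 8$.
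\item[{\rm (4)}] For every $G$, the field $\C(R^{ab}\oplus R^{ab})^G$ is retract rational if and only if all Sylow subgroups of $G$ are cyclic.
\end{enumerate}
\end{theorem}

Both theorems are deduced from a result on arbitrary lattices. For a $P$-lattice $M$, let $\Sha(P,M)$ be the group of classes in $H^2(P,M)$ which vanish on every cyclic subgroup. This is the group $H^1(P,[M]^{fl})$, Voskresenskii's obstruction to the rationality of the algebraic torus with character lattice $M$. The group $\cI_p$ below is the stable birational invariant of Benoist and Ottem \cite{BeO} that compares the two coniveau filtrations on $H^3(-,\Z/p)$; see Definition \ref{d:diag}.

\begin{theorem}\label{t:lattice}
Let $M$ be a faithful $G$-lattice, and suppose that a Sylow $p$-subgroup $P$ of $G$ is bicyclic and not cyclic. Put
\[
H=H^2(P,\C^\times),\qquad \Lambda=\Hom(\Sha(P,M),H).
\]
Let $\cE$ be the $\F_p$-vector space of all $N_G(P)$-equivariant maps of sets $\Psi:\Lambda\to H[p]$, and let $\cE_0$ be the subspace of affine maps. Then
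\[
\dim_{\F_p}\cI_p\bigl(\C(M)^G\bigr)\ \ge\ \dim_{\F_p}\cE/\cE_0 .
\]
In particular, if $\cE\ne\cE_0$, then $\C(M)^G$ has no decomposition of the diagonal and is not retract rational.
\end{theorem}

\begin{theorem}\label{t:bicyclic}
Let $M$ be a faithful $G$-lattice.
\begin{enumerate}
\item[{\rm (1)}] If $G$ is a bicyclic $p$-group and $|\Sha(G,M)|\ge3$, then $\C(M)^G$ is not retract rational.
\item[{\rm (2)}] If $G=C_2\times C_2$, then $\C(M)^G$ is stably rational if and only if it is retract rational, if and only if $|\Sha(G,M)|\le 2$.
\item[{\rm (3)}] If some Sylow subgroup of $G$ is bicyclic and not cyclic, then as $M$ varies the fields $\C(M)^G$ fall into infinitely many stable isomorphism classes.
\end{enumerate}
\end{theorem}

By (2), the lattice $J_G\oplus J_G$ of rank $6$ over $G=C_2\times C_2$ has an invariant field which is not retract rational. Thus the stable rationality proved in \cite{HKY} for rank at most $5$ is optimal. All our statements of non-retract rationality hold over every field $k$ of characteristic $0$, since a retraction over $k$ is defined over a finitely generated subfield, which embeds in $\C$.

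The classification is not complete. We do not decide the groups for which condition (ii) occurs at an odd prime, the smallest being $S_3\times C_3$. Nor does the method decide the rationality problem for the generic division algebra.

The proof starts from an idea of Artin and Mumford \cite{AM}: cut the ramification divisor of a Brauer class into pieces and keep some of them. Here the pieces are indexed by $\Lambda$. A map $\Psi$ therefore prescribes a new system of residues. If $\cI_p=0$, this system is realized by a Brauer class, up to unramified characters. We then use equivariant $K$-theory to remove those characters, and the resulting class forces $\Psi$ to be affine. The use of a torsion-free $K$-theory to control classes in codimension two is in the spirit of Karpenko's work on Severi--Brauer varieties \cite{Kar}. Two recent papers are related. Quotients of rational varieties by birational actions of $(\Z/p)^r$, which are stably irrational and have trivial Brauer group, are constructed in \cite{HB}. A model of a multiplicative invariant field with a full exceptional collection and a non-zero Brauer group is studied in \cite{LZZ}.

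Section 2 collects the facts we need on lattices and residues. Section 3 contains the $K$-theoretic argument. Theorem \ref{t:lattice} is proved in Section 4, and the other theorems in Section 5.

\bigskip
Terminology and notations. $C_n$ is the cyclic group of order $n$, and $A[n]$ is the $n$-torsion of an abelian group $A$. A map $\Psi$ between abelian groups is \emph{affine} if $\Psi-\Psi(0)$ is a homomorphism. $I_G$ is the augmentation ideal of $\Z[G]$, and $J_G=\Z[G]/(\sum_g g)$ is its dual. Rationality is always over $\C$; for retract rationality see \cite{Sa1,Ka}. We identify the roots of unity with $\Q/\Z$ and write $H^1(K)$ for $H^1(K,\Q/\Z)$. Valuations are discrete of rank one and trivial on $\C$, and $\kappa(v)$ is the residue field of $v$.

\section{Preliminaries}

Every $G$-lattice $M$ has a flabby resolution $0\to M\to Q\to E\to0$. Here $Q$ is a permutation lattice and $\widehat H^{-1}(G',E)=0$ for all subgroups $G'$. The class $[M]^{fl}$ of $E$ modulo permutation summands depends only on $M$.

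\begin{prop}[{\cite[Chapters 2 and 9]{Lo}, \cite{CTS}}]\label{p:lattices}
Let $M$ and $M'$ be $G$-lattices.
\begin{enumerate}
\item[{\rm (1)}] If $M'\subset M$ and $M/M'$ is a permutation lattice, then $[M]^{fl}=[M']^{fl}$.
\item[{\rm (2)}] If $M$ and $M'$ are faithful and $[M]^{fl}=[M']^{fl}$, then $\C(M)^G$ and $\C(M')^G$ are stably isomorphic.
\item[{\rm (3)}] The connecting map of a flabby resolution is an isomorphism from $H^1(G,E)$ onto $\Sha(G,M)$.
\end{enumerate}
\end{prop}

\begin{theorem}[{Saltman \cite[Theorem 12]{Sa2}}]\label{t:saltman}
If $M$ is a faithful $G$-lattice, the unramified Brauer group of $\C(M)^G$ is the group of classes in $H^2(G,\Q/\Z\oplus M)$ which vanish on all bicyclic subgroups.
\end{theorem}

A valuation $v$ of a field $K$ has a residue map $\partial_v:\Br(K)\to H^1(\kappa(v))$. If $w$ extends $v$ to a field $K'\supset K$ with ramification index $e(w/v)$, then
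\begin{equation}\label{e:res}
\partial_w(f_{K'})=e(w/v)\,\res(\partial_vf).
\end{equation}
If $w$ is trivial on $K$, then $\partial_w(f_{K'})=0$. If $K'/K$ is finite, then $\partial_v\circ\cor=\sum_{w|v}\cor\circ\,\partial_w$. See \cite{GS,Ro}.

Suppose that $K$ is finitely generated over $\C$. A valuation of $K$ is \emph{divisorial} if it comes from a prime divisor on a normal model. Its restriction to a subfield containing $\C$ is either trivial or a multiple of a divisorial valuation, by Abhyankar's inequality. Finitely many divisorial valuations can be realized as prime divisors on one smooth projective model, which may be chosen to dominate a given one.

A character in $H^1(K)$ is \emph{unramified} if it is unramified at all divisorial valuations of $K$. This property is preserved by restriction and corestriction. A rational function field over $\C$ has no non-zero unramified character.

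\begin{defn}\label{d:diag}
Let $X$ be a smooth projective complex variety of dimension $n$. We say that $X$, or its function field, has a \emph{decomposition of the diagonal} if
\[
\Delta_X=X\times x+\sum_i n_iZ_i\quad\text{in }CH_n(X\times X),
\]
where $x$ is a point and no $Z_i$ dominates the first factor. This holds if $X$ is retract rational, and it implies $\Br(X)=0$ \cite[Section 1]{CTP}.

Let $N^1\subset H^3(X,\Z/p)$ be the subgroup of classes vanishing on a dense open set. Let $\widetilde N^1\subset N^1$ be generated by the classes $j_*u$, where $j:Y\to X$ is a morphism from a smooth projective variety of dimension $n-1$ and $u\in H^1(Y,\Z/p)$. The finite group $\cI_p(X)=N^1/\widetilde N^1$ is a stable birational invariant \cite[Section 2]{BeO}. We also denote it by $\cI_p(\C(X))$.
\end{defn}

The residue maps form a complex
\begin{equation}\label{e:gersten}
\Br(\C(X))\longrightarrow\bigoplus_D H^1(\C(D))\longrightarrow\bigoplus_x\Q/\Z ,
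\end{equation}
where $D$ runs over the prime divisors of $X$ and $x$ over the points of codimension two. A \emph{residue cycle} is a family $\rho=(\rho_D)$ which is killed by $p$ and lies in the kernel of the second map. Residue cycles can be pushed forward along proper generically finite morphisms, by corestriction \cite{Ro}. By Bloch and Ogus \cite{BlO}, the group of residue cycles modulo the image of $\Br(\C(X))[p]$ is identified with $N^1$, compatibly with push-forward.

\begin{lemma}\label{l:coniveau}
{\rm (1)} If a residue cycle $\rho$ has class zero in $\cI_p(X)$, then there is $f\in\Br(\C(X))$ such that $\partial_Df-\rho_D$ is unramified for every prime divisor $D$ of $X$.

{\rm (2)} If $X$ has a decomposition of the diagonal, then $\cI_p(X)=0$.
\end{lemma}

\begin{proof}
(1) If $j(Y)$ is a divisor $D$, then $j_*u$ is represented by the unramified character $\cor_{\C(Y)/\C(D)}(u)$. Otherwise $j_*u$ is supported in codimension two and vanishes. The assertion now follows from the description of $N^1$.

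(2) For each $i$, choose a prime divisor of $X$ which contains the first projection of $Z_i$ and is smooth at its generic point. Let $j_i:Y_i\to X$ be a resolution of this divisor which is an isomorphism over its smooth locus. Then $Z_i$ lifts birationally to $\widetilde Z_i\subset Y_i\times X$. For $\alpha\in H^3(X,\Z/p)$ we obtain $\alpha=\Delta_X^*\alpha=\sum_i n_i\,j_{i*}(\widetilde Z_i^*\alpha)$, where $\widetilde Z_i^*\alpha\in H^1(Y_i,\Z/p)$.
\end{proof}

\section{Brauer classes on linear quotients}

In this section $\Gamma$ is a finite group and $V$ is a complex representation of $\Gamma$ on which the action is free outside a closed set of codimension at least two. Put $K=\C(V)^\Gamma$. A class $c\in H^2(\Gamma,\C^\times)$ gives a class in $\Br(K)$, which we denote by the same letter. It has no residue along any prime divisor of $V/\Gamma$. For commuting elements $g,h\in\Gamma$, let $c(g,h)\in\C^\times$ be the commutator of their lifts to the central extension defined by $c$.

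\begin{defn}\label{d:pair}
Let $g,h\in\Gamma$ commute. Let $e$ be the order of $g$ and $\epsilon=\exp(2\pi i/e)$. For $t\in\C^\times$, let $\lambda(t)$ act by $t^j$ on the $\epsilon^j$-eigenspace of $g$ in $V$, where $0\le j<e$. Then $\lambda(\epsilon)=g$, and $\lambda(t)$ commutes with $h$. Let $A=\langle h\rangle\times\mu_e$ act on $W=V\times\mathbb A^1$ factorwise. The smooth morphism
\[
\mu:V\times\mathbb G_m\to V,\qquad (x,t)\mapsto\lambda(t)x,
\]
is equivariant for the homomorphism $A\to\Gamma$ with $h\mapsto h$ and $\epsilon\mapsto g$. It embeds $K$ in
\[
K_{g,h}=\C(W)^A=\C(V)^{\langle h\rangle}(t^e).
\]
Let $w_{g,h}$ be the $t^e$-adic valuation of $K_{g,h}$. Its residue field $\C(V)^{\langle h\rangle}$ is rational, because $h$ is diagonalizable. For $f\in\Br(K)$, write $\partial_{g,h}f$ for the residue of $f_{K_{g,h}}$ at $w_{g,h}$.
\end{defn}

A class in $H^2(A,\C^\times)$ is determined by its commutator pairing. Hence a class $c\in H^2(\Gamma,\C^\times)$ becomes the cyclic algebra $(\chi,t^e)$ over $K_{g,h}$, where $\chi$ is the character of $\langle h\rangle$ with $\chi(h)=c(g,h)^{\pm1}$. Therefore
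\begin{equation}\label{e:comm}
\partial_{g,h}c=0\iff c(g,h)=1 .
\end{equation}

\begin{theorem}\label{t:K}
Let $f\in\Br(K)$. Suppose that the residue of $f$ along every prime divisor of $V/\Gamma$ is an unramified character. Then there is $c\in H^2(\Gamma,\C^\times)$ such that $\partial_{g,h}f=\partial_{g,h}c$ for all commuting $g,h\in\Gamma$.
\end{theorem}

We write $\mathbf K_i$ for algebraic $K$-theory with coefficients in $\Q/\Z$. There are exact sequences
\[
0\to K_i\otimes\Q/\Z\to\mathbf K_i\to(K_{i-1})_{\rm tors}\to0 .
\]
For a field $k\supset\C$ they give $\mathbf K_1(k)=k^\times\otimes\Q/\Z=H^1(k)$. Since $K_2(\C)$ is divisible, they also give
\[
\mathbf K_2(k)=(K_2(k)\otimes\Q/\Z)\oplus\mathbf K_2(\C).
\]
The first projection followed by the Galois symbol is a natural map $\nu:\mathbf K_2(k)\to\Br(k)$. For a valuation $v$ of $k$, the boundary map $\mathbf K_2(k)\to\mathbf K_1(\kappa(v))$ is the tame symbol on the first summand and zero on the second. We fix the sign of $\nu$ so that this boundary map equals $\partial_v\circ\nu$.

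\begin{lemma}\label{l:lift}
Let $Y$ be a smooth projective complex variety. Every unramified character $u\in H^1(\C(Y))=\mathbf K_1(\C(Y))$ is the restriction of a class in $\mathbf K_1(Y)$.
\end{lemma}

\begin{proof}
Write $u=\varphi\otimes\frac1m$. Since $u$ is unramified, $\varphi\cO_Y=\mathcal L^m$ for an invertible fractional ideal $\mathcal L$. Let $\ell=[\mathcal L]\in K_0(Y)$. Then $\ell^m=1$ and $\ell-1$ is nilpotent, so $\ell-1$ is a torsion element.

Let $T$ be the Grothendieck group of coherent torsion sheaves on $Y$. It is a $K_0(Y)$-module. By the localization sequence \cite{Qu}, we must show that $\partial\varphi\otimes\frac1m=0$ in $T\otimes\Q/\Z$. For fractional ideals $\mathcal A$ and $\mathcal B$ put $[\mathcal A:\mathcal B]=[\mathcal A/\mathcal C]-[\mathcal B/\mathcal C]\in T$, where $\mathcal C$ is any non-zero fractional ideal contained in both. Up to sign,
\[
\partial\varphi=[\cO_Y:\mathcal L^m]=(1+\ell+\cdots+\ell^{m-1})\,[\cO_Y:\mathcal L].
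\]
This differs from $m[\cO_Y:\mathcal L]$ by a torsion element, which proves the lemma.
\end{proof}

For a scheme $Z$ with an action of $\Gamma$, let $\mathbf G_i^\Gamma(Z)$ be the $K$-theory of equivariant coherent sheaves with coefficients in $\Q/\Z$. We use its localization sequences, proper push-forward, flat pull-back and homotopy invariance \cite{Th}. If the action is free, then $\mathbf G_i^\Gamma(Z)=\mathbf G_i(Z/\Gamma)$. For any representation $V'$ of any finite group $\Gamma'$, homotopy invariance gives
\begin{equation}\label{e:vanish}
\mathbf G_1^{\Gamma'}(V')=R(\Gamma')\otimes\mathbf K_1(\C)=0,
\end{equation}
where $R(\Gamma')$ is the representation ring.

\begin{proof}[Proof of Theorem \ref{t:K}]
Step 1. We construct a class $f'\in\Br(K)$ with the same residues as $f$ on $V/\Gamma$.

Let $\bar D_1,\dots,\bar D_r$ be the prime divisors of $V/\Gamma$ along which $f$ ramifies, and let $u_i$ be the residues. Let $D_i\subset V$ be the reduced preimage of $\bar D_i$, and put $D=\bigcup_i D_i$. Choose a smooth projective model $Y_i$ of $\bar D_i$. By Lemma \ref{l:lift}, $u_i$ lifts to a class $\tilde u_i\in\mathbf K_1(Y_i)$.

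Let $Z_i\subset V\times Y_i$ be the closure of the graph of the invariant rational map $D_i\dashrightarrow Y_i$. The projection $Z_i\to D_i$ is proper, birational and equivariant. Pull $\tilde u_i$ back to $Z_i$, push it forward to $D$, and sum over $i$. This gives a class $z\in\mathbf G_1^\Gamma(D)$ whose value at the generic point of $\bar D_i$ is $u_i$.

By \eqref{e:vanish}, $z$ is the boundary of a class $y\in\mathbf G_2^\Gamma(V\setminus D)$. Let $y_K\in\mathbf K_2(K)$ be its restriction to the generic point, and put $f'=\nu(y_K)$. The action is free in codimension one, so $f'$ and $f$ have the same residue along every prime divisor of $V/\Gamma$.

\medskip
Step 2. We show that $\partial_{g,h}f'=0$ for all commuting $g,h$.

Use the notation of Definition \ref{d:pair}, and put $W^\circ=V\times\mathbb G_m$. Let $D'$ be the closure of $\mu^{-1}(D)$ in $W$. Let $Z_i'$ be the closure of $(\mu\times{\rm id})^{-1}(Z_i)$ in $W\times Y_i$. The construction of Step 1, applied to the $Z_i'$ and the same classes $\tilde u_i$, gives a class $z'\in\mathbf G_1^A(D')$. By flat base change, its restriction to $\mu^{-1}(D)$ is $\mu^*z$.

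By \eqref{e:vanish} for $W$, the class $z'$ is the boundary of some $y'\in\mathbf G_2^A(W\setminus D')$. On $W^\circ\setminus D'$ the difference $\mu^*y-y'$ has boundary zero, so it extends to $W^\circ$. By \eqref{e:vanish} for the representation $V\times\{0\}$ of $A$, it extends further to $W$. Hence $\mu^*y$ extends to $W\setminus D'$.

The open set $W\setminus D'$ contains the generic point of the divisor $t=0$. Let $\cO$ be the local ring of $W$ at this point. Then $\cO^A$ is the valuation ring of $w_{g,h}$. Taking $A$-invariants is an exact functor, and it induces a map $\mathbf G_2^A(\cO)\to\mathbf K_2(\cO^A)$. At the generic point this map is the descent isomorphism $\mathbf G_2^A(\C(W))\simeq\mathbf K_2(K_{g,h})$, which carries $\mu^*y$ to the image of $y_K$. So the image of $y_K$ comes from $\mathbf K_2(\cO^A)$, and its boundary is zero.

\medskip
Step 3. The class $c=f-f'$ has no residue along any prime divisor of $V/\Gamma$. Its restriction to $\C(V)$ lies in $\Br(V)=0$, so $c\in H^2(\Gamma,\C(V)^\times)$. Consider the exact sequence
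\[
0\to\C^\times\to\C(V)^\times\to{\rm Div}(V)\to0 .
\]
The image of $c$ in $H^2(\Gamma,{\rm Div}(V))$ is its family of residues, which is zero. Thus $c$ comes from $H^2(\Gamma,\C^\times)$. By Step 2, $\partial_{g,h}f=\partial_{g,h}c$.
\end{proof}

\section{Lattices and bicyclic Sylow subgroups}

We keep the hypotheses and notation of Theorem \ref{t:lattice}. Write
\[
P=\langle\sigma\rangle\times\langle\tau\rangle\simeq C_{p^a}\times C_q,\qquad p\le q\le p^a .
\]
Put $N=N_G(P)$, $L=\C(M)$, $L_G=L^G$ and $L_P=L^P$.

The map $\eta\mapsto\eta(\sigma,\tau)$ is an isomorphism from $H=H^2(P,\C^\times)$ onto $\mu_q$. Let $\omega$ be a generator of $H[p]$. Its commutator pairing is a non-zero multiple of the determinant on $P/P^p$. Hence $\omega$ is inflated from $P/P^p$, and it vanishes on every proper subgroup of $P$.

Let $B=H\oplus\Sha(P,M)$. Every element of $B$ vanishes on all cyclic subgroups of $P$. By restriction to $\langle\sigma\rangle$ and corestriction, $B$ is killed by $q$. The inclusion $\C^\times\times M\subset L^\times$ gives an $N$-equivariant map $B\to\Br(L_P)$. Through this map we may take residues of the elements of $B$ at any valuation of any extension of $L_P$.

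\begin{lemma}\label{l:label}
Let $w$ be a valuation of a field $K\supset L_P$ with $\partial_w\omega\ne0$. Then there is a unique $\zeta_w\in\Lambda$ such that
\[
\partial_w\beta=\partial_w\bigl(\zeta_w(\beta)\bigr)\qquad\text{for all }\beta\in\Sha(P,M).
\]
\end{lemma}

\begin{proof}
We may assume that $K$ is complete. The extension $L/L_P$ gives a homomorphism from the absolute Galois group of $K$ to $P$. It is surjective, because $\omega$ vanishes on proper subgroups. The image $I$ of the inertia group is cyclic. If $I\subset P^p$, then $\omega$ is inflated from $P/I$ and has no residue. Hence $I\not\subset P^p$, and $P/I$ is cyclic.

Every element of $B$ vanishes on $I$. It is therefore split by the unramified extension of $K$ with group $P/I$, and its residue is a character of $P/I$. So $\partial_w(B)$ is cyclic of order dividing $q$. Since $\partial_w\omega\ne0$, the map $\partial_w$ is injective on $H$. It follows that $\partial_w:H\to\partial_w(B)$ is an isomorphism.
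\end{proof}

\begin{defn}\label{d:rho}
Fix $\Psi\in\cE$. For a valuation $w$ of an extension of $L_P$, put
\[
\rho_w=\partial_w\bigl(\Psi(\zeta_w)\bigr)\ \text{ if }\partial_w\omega\neq0,\qquad \rho_w=0\ \text{ if }\partial_w\omega=0 .
\]
For a valuation $v$ of $L_G$, put $\rho^G_v=\sum_{v'}\cor(\rho_{v'})\in H^1(\kappa(v))$, where $v'$ runs over the extensions of $v$ to $L_P$.
\end{defn}

In all cases $\rho_w$ is a multiple of $\partial_w\omega$. If $w'$ extends $w$ to a larger field, then
\begin{equation}\label{e:rho}
\rho_{w'}=e(w'/w)\,\res(\rho_w).
\end{equation}
Indeed, if $\partial_{w'}\omega=0$, both sides vanish by \eqref{e:res}. Otherwise $\partial_w\omega\ne0$, and $\zeta_{w'}=\zeta_w$ by the uniqueness in Lemma \ref{l:label}.

\begin{lemma}\label{l:cycle}
On every smooth projective model $X$ of $L_G$, the family $(\rho^G_D)_D$ is a residue cycle.
\end{lemma}

\begin{proof}
Choose a smooth projective model $X'$ of $L_P$ which maps to $X$, and on which all elements of the finite group $B$ are unramified outside one simple normal crossing divisor. The family $(\rho_D^G)$ is the push-forward of the family $(\rho_{D'})$ on $X'$. So it suffices to treat the latter.

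Let $x\in X'$ have codimension two. If $x$ lies on at most one component of the divisor, then all second residues of $\omega$ at $x$ vanish by \eqref{e:gersten}, and there is nothing to prove. Suppose that $x$ lies on two components $D_1$ and $D_2$. Put $\xi_i=\partial_x\circ\partial_{D_i}:B\to\Q/\Z$. By \eqref{e:gersten}, $\xi_1+\xi_2=0$.

If $\xi_1(\omega)=0$, then $\partial_x\rho_{D_1}=\partial_x\rho_{D_2}=0$. Otherwise each $\xi_i$ is injective on $H$, and $\xi_i(\beta)=\xi_i(\zeta_{D_i}(\beta))$ for all $\beta\in\Sha(P,M)$. This forces $\zeta_{D_1}=\zeta_{D_2}$. Hence
\[
\partial_x\rho_{D_1}+\partial_x\rho_{D_2}=(\xi_1+\xi_2)\bigl(\Psi(\zeta_{D_1})\bigr)=0. \qedhere
\]
\end{proof}

\begin{lemma}\label{l:fusion}
Let $w$ be a valuation of a field $K\supset L_P$ which lies over a valuation $v$ of $L_G$. Then $e(w/v)\,\res(\rho_v^G)=[N:P]\,\rho_w$.
\end{lemma}

\begin{proof}
We may assume that $K$ is complete. Let $\widehat L_G$ be the completion of $L_G$ at $v$. The algebra $L_P\otimes_{L_G}\widehat L_G$ is the product of the completions of $L_P$ at the valuations $v'$ over $v$. Let $\theta$ be the Brauer class of this algebra whose component at $v'$ is $\Psi(\zeta_{v'})$ if $\partial_{v'}\omega\neq0$, and zero otherwise. Then $\rho^G_v=\partial_v(\cor\theta)$.

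Write $L_P\otimes_{L_G}K=\prod_jK_j$, and let $w_j$ be the valuation of $K_j$. Corestriction commutes with base change, so \eqref{e:res} and \eqref{e:rho} give
\[
e(w/v)\,\res(\rho^G_v)=\sum_j\cor(\rho_{w_j}).
\]
Here $K_j$ is viewed as an extension of $L_P$ through the first tensor factor.

Let $P_0\subset P$ be the image of the absolute Galois group of $K$. The fields $K_j$ correspond to the orbits of $P_0$ on $G/P$. For the orbit of $xP$, the absolute Galois group of $K_j$ has image $P\cap x^{-1}P_0x$ in $P$. Since $\omega$ vanishes on proper subgroups, $\rho_{w_j}=0$ unless $P_0=P$ and $x\in N$. If $P_0\ne P$, both sides of the asserted formula are zero.

Suppose that $P_0=P$ and $x\in N$. Then $K_j=K$, with the embedding of $L_P$ twisted by the automorphism $x$. Thus $\partial_{w_j}=\partial_w\circ x$ on $B$. If $\partial_w\omega=0$, then $\rho_{w_j}=\rho_w=0$. Otherwise $\zeta_{w_j}=x^{-1}\cdot\zeta_w$, and the equivariance of $\Psi$ gives
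\[
\rho_{w_j}=\partial_w\bigl(x\,\Psi(x^{-1}\cdot\zeta_w)\bigr)=\rho_w .
\]
There are $[N:P]$ such terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lattice}]
Step 1. We embed $L_P$ in the invariant field of a linear action.

Take a flabby resolution $0\to M\to Q\to E\to0$ of $P$-lattices. Let $\Z^2$ act on $E$ through the surjection $\Z^2\to P$ given by $\sigma,\tau$. Let $n$ be the order of the torsion subgroup of the finitely generated group $H^1(\Z^2,E)$. Put
\[
S=\Hom(E,\mu_n),\qquad \Gamma=S\rtimes P .
\]
An element $s\in S$ acts on $\C[Q]$ by multiplying each monomial by the value of $s$ on its image in $E$. Together with the action of $P$, this gives a faithful action of $\Gamma$. It is linear in the variables corresponding to a permuted basis of $Q$. So $\C(Q)=\C(V_0)$ for a faithful representation $V_0$ of $\Gamma$.

Put $V=V_0\oplus V_0$ and $K=\C(V)^\Gamma$. The action on $V$ is free in codimension one, so Section 3 applies. The group $S$ fixes $L\subset\C(V_0)$, and therefore $L_G\subset L_P\subset K$.

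\medskip
Step 2. We show that every element of $\Lambda$ comes from a commuting pair.

The projection $\Gamma\to S$ is a $1$-cocycle, which we denote by $\pi$. Consider the exact sequence of $\Gamma$-modules
\[
0\to\C^\times\times M\to\C[Q]^\times\to E\to0 .
\]
Let $\beta\in\Sha(P,M)$ correspond to $\gamma\in H^1(P,E)$ by Proposition \ref{p:lattices}(3). The connecting map of this sequence sends $\gamma$ to $(\pm\pi\cup\gamma,\beta)$, and this class vanishes in $H^2(\Gamma,\C(V)^\times)$. Hence the image of $\beta$ in $\Br(K)$ is that of the class $c_\beta=\mp\pi\cup\gamma\in H^2(\Gamma,\C^\times)$.

The commuting pairs $(g,h)=(x\sigma,y\tau)$ with $x,y\in S$ correspond bijectively to the cocycles $z\in Z^1(\Z^2,S)$. For such a pair,
\[
\eta(g,h)=\eta(\sigma,\tau)\quad(\eta\in H),\qquad c_\beta(g,h)=(z\cup\gamma)^{\pm1}\in H^2(\Z^2,\C^\times)=\C^\times ,
\]
with a fixed sign. By \eqref{e:comm} we have $\partial_{g,h}\omega\ne0$. Write $\zeta(z)\in\Lambda$ for the element attached to $w_{g,h}$ by Lemma \ref{l:label}. Again by \eqref{e:comm}, it is determined by
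\[
\bigl(\zeta(z)(\beta)\bigr)(\sigma,\tau)=(z\cup\gamma)^{\pm1}.
\]
Thus $\zeta:Z^1(\Z^2,S)\to\Lambda$ is a homomorphism.

Inflation embeds the finite group $H^1(P,E)$ in $H^1(\Z^2,E)$. By the choice of $n$, it embeds further in $H^1(\Z^2,E)/n\subset H^1(\Z^2,E/n)$. By Poincar\'e duality for $\Z^2$, the cup product identifies $H^1(\Z^2,S)$ with the character group of $H^1(\Z^2,E/n)$. So every character of $H^1(P,E)$ has the form $\gamma\mapsto z\cup\gamma$. It follows that $\zeta$ is surjective.

\medskip
Step 3. We choose a model of $L_G$.

Let $\mathcal W$ consist of the valuations of $K$ given by the prime divisors of $V/\Gamma$, together with the valuations $w_{g,h}$ for all commuting pairs in $\Gamma$. Take any smooth projective model $X_0$ of $L_G$. The rational map $V/\Gamma\dashrightarrow X_0$ is a flat morphism on a dense open set. A prime divisor meeting this open set dominates either $X_0$ or a prime divisor of $X_0$. Only finitely many members of $\mathcal W$ remain, and they are divisorial. Hence there is a smooth projective model $X$ dominating $X_0$ such that every $w\in\mathcal W$ is either trivial on $L_G$ or lies over a prime divisor of $X$.

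By Lemma \ref{l:cycle}, $\Psi\mapsto(\rho_D^G)_D$ defines a linear map $\cE\to\cI_p(X)$. It remains to prove that its kernel lies in $\cE_0$.

\medskip
Step 4. Let $\Psi$ be in the kernel. By Lemma \ref{l:coniveau}(1) there is $f\in\Br(L_G)$ such that $\partial_Df-\rho^G_D$ is unramified for every prime divisor $D$ of $X$. By \eqref{e:res} and Lemma \ref{l:fusion},
\begin{equation}\label{e:key}
\partial_wf-[N:P]\,\rho_w\ \text{ is unramified for every }w\in\mathcal W .
\end{equation}
This includes the case where $w$ is trivial on $L_G$, since both terms are then zero.

If $w$ comes from a prime divisor of $V/\Gamma$, then $\partial_w\omega=0$, and so $\rho_w=0$. Thus $f_K$ satisfies the hypothesis of Theorem \ref{t:K}. Let $c\in H^2(\Gamma,\C^\times)$ be the class given by that theorem. The residue field of $w_{g,h}$ is rational, so \eqref{e:key} becomes
\[
\partial_{g,h}c=[N:P]\,\rho_{w_{g,h}}\qquad\text{for all commuting }g,h\in\Gamma .
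\]

If $g,h\in S$, then $\omega(g,h)=1$, and the right side is zero. Hence $c(g,h)=1$ by \eqref{e:comm}. If $(g,h)=(x\sigma,y\tau)$ corresponds to the cocycle $z$, then \eqref{e:comm} gives
\begin{equation}\label{e:final}
c(x\sigma,y\tau)=\bigl(\Psi(\zeta(z))(\sigma,\tau)\bigr)^{[N:P]} .
\end{equation}

\medskip
Step 5. Let $\widetilde\Gamma$ be the central extension defined by $c$, and denote lifts to $\widetilde\Gamma$ by tildes. By Step 4, the preimage of $S$ is an abelian normal subgroup. Therefore
\[
c(x\sigma,y\tau)=\tilde x\cdot{}^{\sigma}\tilde y\cdot({}^{\tau}\tilde x)^{-1}\cdot\tilde y^{-1}\cdot c(\sigma,\tau),
\]
and the right side is an affine function of $z$. Since $[N:P]$ is prime to $p$, formula \eqref{e:final} shows that $\Psi\circ\zeta$ is affine. As $\zeta$ is a surjective homomorphism, $\Psi$ is affine. This proves the inequality. The last assertion of the theorem follows from Lemma \ref{l:coniveau}(2).
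\end{proof}

\section{Rationality problems}

A relation module fits into an exact sequence
\[
0\to R^{ab}\to\Z[G]^{d}\to I_G\to0 .
\]
By Schanuel's Lemma, any two relation modules of $G$ become isomorphic after adding free modules; see \cite{HKY}. The restriction of $R^{ab}$ to a subgroup $G'$ is a relation module of $G'$, because the preimage of $G'$ in $F$ is free. Dimension shifting gives
\begin{equation}\label{e:H2}
H^2(G',R^{ab})\simeq\widehat H^0(G',\Z)=\Z/|G'| .
\end{equation}
Under these isomorphisms the restriction maps are the natural projections, and $N_G(G')$ acts trivially.

We need one positive result. For $n=2$ it is due to Snider \cite{Sn}, and for $n\equiv2\pmod4$ to David \cite{Da}. The first step of the proof follows \cite{Ku,HKY}. The second is the classical passage from two solutions of a Riccati recurrence to its coefficients.

\begin{lemma}\label{l:positive}
If $G=C_n$ or $C_n\times C_2$, then $\C(R^{ab})^G$ is stably rational. If $G=C_n\times C_2$ with $n\ge2$, then so is $\C(J_G)^G$.
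\end{lemma}

\begin{proof}
For $C_n$ the trivial lattice $\Z$ is the relation module of the presentation with one generator. So $[R^{ab}]^{fl}=0$. Since $\C(\Z[C_n])^{C_n}$ is rational, Proposition \ref{p:lattices}(2) gives the result. Now let $G=C_n\times C_2$ with $n\ge2$.

\medskip
Step 1. Take $d=2$, and let $M_1$ be the image of $[F,F]$ in $R^{ab}$. Then $R^{ab}/M_1=R/[F,F]\simeq\Z^2$ has trivial action. The module $M_1$ is generated by one commutator, and $M_1\otimes\Q\simeq J_G\otimes\Q$. Hence $M_1\simeq J_G$. By Proposition \ref{p:lattices} it suffices to treat $\C(J_G)^G$.

\medskip
Step 2. The field $\C(J_G)$ is generated by $x_i,y_i$ for $i\in\Z/n$, subject to $\prod_ix_iy_i=1$. The group $C_n$ shifts the indices, and $C_2$ exchanges $x_i$ and $y_i$. Define $s_i$ and $t_i$ by
\[
x_{i+1}=s_i-t_i/x_i,\qquad y_{i+1}=s_i-t_i/y_i .
\]
These elements are fixed by $C_2$. We have
\[
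t_i=x_iy_i\,\frac{x_{i+1}-y_{i+1}}{x_i-y_i},
\]
so $\prod_it_i=1$.

The composite of the $n$ maps $u\mapsto s_i-t_i/u$ is a fractional linear transformation over $\C(s,t)$ which fixes $x_0$ and $y_0$. It is not the identity, because its derivative at $x_0$ is $(\prod_ix_i)^{-2}$. So $x_0$ and $y_0$ are the roots of a quadratic polynomial over $\C(s,t)$. They generate $\C(J_G)$ over $\C(s,t)$. Comparing degrees and transcendence degrees, we find
\[
\C(J_G)^{C_2}=\C(s,t)=\C(\Z[C_n]\oplus J_{C_n}).
\]
Finally, $J_{C_n}\simeq I_{C_n}$ has flabby class zero, and Proposition \ref{p:lattices}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rel}]
Step 1. Suppose that $\C(R^{ab})^G$ has a decomposition of the diagonal, and let $P$ be a non-cyclic Sylow $p$-subgroup. By \eqref{e:H2}, a class of order $p$ in $H^2(G,R^{ab})$ vanishes on every subgroup which contains no Sylow $p$-subgroup. The unramified Brauer group is zero, so $P$ is bicyclic by Theorem \ref{t:saltman}.

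\medskip
Step 2. Use the notation of Section 4, with $M=R^{ab}$. By \eqref{e:H2},
\[
\Sha(P,R^{ab})=p^a\Z/p^aq\Z\simeq\Z/q
\]
with trivial action of $N$. Hence $\Lambda\simeq H$ as $N$-modules. The group $N$ acts on $H$ through a subgroup $\Delta$ of $(\Z/q)^\times$. The order of $\Delta$ is prime to $p$, because $P$ acts trivially.

Choose a generator $\eta$ of $H$, written additively, and define
\[
\Psi(u)=(q/p)\,u\quad\text{if }u\in\Delta\eta,\qquad\Psi(u)=0\quad\text{otherwise}.
\]
This map is equivariant, and $\Psi(0)=0$. By Theorem \ref{t:lattice} it is a homomorphism. It is non-zero at $\eta$, and hence at every generator of $H$. So $\Delta=(\Z/q)^\times$. Since the order of $\Delta$ is prime to $p$, we get $q=p$. Then $H$ is dual to $\bigwedge^2(P/P^p)$, and $\Delta$ is the image of the determinant. This is condition (ii).

\medskip
Step 3. Conversely, suppose that every Sylow subgroup $P$ is cyclic or isomorphic to $C_{2^a}\times C_2$. By Lemma \ref{l:positive}, $\C(R^{ab})^P$ is stably rational. Let $X$ be a smooth projective model of $\C(R^{ab})^G$. Pushing forward from a model of $\C(R^{ab})^P$, we obtain a decomposition of $[G:P]\Delta_X$. The indices $[G:P]$ have greatest common divisor $1$, and all points of the unirational variety $X$ are rationally equivalent. Hence $X$ has a decomposition of the diagonal.
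\end{proof}

\begin{proof}[Proof of Theorem \ref{t:classes}]
(1) For odd $p$, a group of odd order does not map onto $\F_p^\times$. So condition (ii) of Theorem \ref{t:rel} cannot occur. The converse is Theorem \ref{t:known}(1).

(2) An abelian Sylow subgroup of a nilpotent group is central. So condition (ii) can occur only for $p=2$. The groups which remain are $C_n$ and $C_n\times C_2$, and Lemma \ref{l:positive} applies to them.

(3) Suppose that there is a decomposition of the diagonal. Then a Sylow $2$-subgroup is cyclic or isomorphic to $C_{2^a}\times C_2$. Unless it is $C_2\times C_2$, its automorphism group is a $2$-group, and Burnside's transfer theorem shows that $G$ is not simple. By Gorenstein and Walter \cite{GW}, $G\simeq PSL_2(\F_{\ell^f})$ with $\ell$ prime and $\ell^f\equiv\pm3\pmod8$. Thus $f$ is odd. A Sylow $\ell$-subgroup is elementary abelian of rank $f$, so $f=1$. Conversely, these groups have Sylow $2$-subgroup $C_2\times C_2$, and their other Sylow subgroups are cyclic.

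(4) One direction is Theorem \ref{t:known}(1). For the other, let $P$ be a non-cyclic Sylow $p$-subgroup. If $P$ is not bicyclic, then the unramified Brauer group is non-zero, as in Step 1 above. If $P$ is bicyclic, then $\Lambda\simeq H\oplus H$. Put $\Psi(u,0)=(q/p)u$, and $\Psi(u,u')=0$ for $u'\ne0$. This map is equivariant and not affine, so Theorem \ref{t:lattice} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bicyclic}]
(1) The group $G=P$ is not cyclic, because $\Sha(G,M)\ne0$. It acts trivially on $\Lambda$ and on $H$. Since $\Sha(G,M)$ is killed by $q$, we have $|\Lambda|=|\Sha(G,M)|$. Therefore
\[
\dim\cE/\cE_0=|\Lambda|-1-\dim_{\F_p}\Lambda/p\Lambda .
\]
This is positive when $|\Lambda|\ge3$.

(2) By Kunyavskii \cite{Ku}, every lattice over $G=C_2\times C_2$ satisfies $[M]^{fl}=r\,[J_G]^{fl}$ for some $r\ge0$; see also \cite[Section 5]{HKY}. We have $\Sha(G,J_G)=H^3(G,\Z)\simeq\Z/2$. Hence $|\Sha(G,M)|=2^r$ by Proposition \ref{p:lattices}(3). If $r\ge2$, apply (1). If $r\le1$, then $\C(M)^G$ is stably isomorphic to $\C(\Z[G])^G$ or to $\C(J_G)^G$. The first field is rational, and the second is stably rational by Lemma \ref{l:positive}.

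(3) Let $M$ be the direct sum of $r$ copies of $R^{ab}$. Then $\Lambda\simeq H^r$. The group $\Delta$ from the proof of Theorem \ref{t:rel} has order dividing $p-1$, and it acts freely on $\Lambda\setminus\{0\}$. So $\dim\cE\ge(q^r-1)/(p-1)$, while $\dim\cE_0\le r+1$. By Theorem \ref{t:lattice}, the finite groups $\cI_p(\C(M)^G)$ have unbounded order. These groups are invariants of the stable isomorphism class.
\end{proof}

\end{document}
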